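\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[all]{xy}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{eg}[theo]{Example}

\def\CC{\mathbb{C}}
\def\ZZ{\mathbb{Z}}
\def\bfN{\mathbf{N}}
\def\cA{\mathcal{A}}
\def\cQ{\mathcal{Q}}
\def\MC{\mathcal{M}_C}
\def\fM{\mathfrak{M}}
\def\ft{\mathfrak{t}}
\def\fp{\mathfrak{p}}
\def\fc{\mathfrak{c}}
\def\fq{\mathfrak{q}}
\def\sW{\mathsf{W}}
\def\sC{\mathsf{C}}
\def\sD{\mathsf{D}}
\def\Eu{\operatorname{Eu}}
\def\Diff{\operatorname{\mathsf{Diff}}}
\def\Hom{\operatorname{Hom}}
\def\tr{\operatorname{tr}}
\def\rk{\operatorname{rk}}

\begin{document}

\title[Quiver varieties of type D via Coulomb branches]{Quivers with Involutions and Quiver Varieties of Type D via Coulomb Branches}
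\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Coulomb branch of a good gauge theory attached to a linear or cyclic quiver with a reflection is a Nakajima quiver variety of finite or affine type $D$. The isomorphism extends to deformations, resolutions and quantizations. This confirms the type $D$ prediction of three-dimensional mirror symmetry for these Coulomb branches. In particular, the spherical symplectic reflection algebras of binary dihedral wreath products are quantized Coulomb branch algebras.
\end{abstract}

\maketitle

\section{Introduction}

Nakajima and Takayama \cite{NT17} identified the Coulomb branch of a cyclic quiver gauge theory with a bow variety, which is a quiver variety of affine type $A$ when the theory has enough flavors. For the Jordan quiver, Kodera and Nakajima \cite{KN18} identified the quantized Coulomb branch with a spherical cyclotomic Cherednik algebra. These theorems belong to the type $A$ case of the mirror symmetry found by Intriligator and Seiberg \cite{IS96}.

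There is a second infinite family of mirror pairs in \cite{IS96}, attached to the affine diagrams of type $D$. It was enlarged in \cite{dBHOO97,Kap98,HZ99}; see also \cite{GW09,Na15}. It predicts that moduli spaces of instantons on ALE spaces of type $D$ are Coulomb branches of theories with symplectic gauge factors or skew-symmetric matter. For the gauge group $SL_2$, where the variety is a Kleinian surface, this is \cite[Lemma 6.9]{BFN18}. We know of no earlier proof of the general statement.

The theories in question come from quivers with involution $(Q,\tau)$. Perverse sheaves on their representation spaces categorify modules over the Enomoto--Kashiwara algebra \cite{En09,VV11}. Shen, Su and Xiong \cite{SSX25} constructed a homomorphism from a shifted twisted Yangian to their quantized Coulomb branches. They interpreted the appearance of these two algebras as an instance of mirror symmetry, and left the identification of the underlying varieties open.

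We determine the Coulomb branch when $Q$ is a cycle or a line and $\tau$ is a reflection. Number the $\tau$-orbits of vertices of a cycle by $0,\dots,n$. Each end of this chain is a fixed vertex or a fixed edge. The gauge theory is
\[
G=\prod_{k\text{ fixed}}Sp(V_k)\times\prod_{k\text{ not fixed}}GL(V_k),
\]
\[
\bfN=\bigoplus_{k<n}\Hom(V_k,V_{k+1})\oplus\bigoplus_{\text{fixed edges at }k}\wedge^2V_k\oplus\bigoplus_k\Hom(W_k,V_k).
\]
Linear quivers are the case $V_n=0$. Put $r=\sum_k\dim W_k$. We call the theory \emph{good} if it satisfies the lower bounds on the number of flavors in Definition \ref{def:good}. To a good theory we attach a framed quiver of type $D_r^{(1)}$:
\[
\xymatrix@R=.2pc@C=1.6pc{
U_1^+\ar@{-}[dr]&&&&&U_{r-1}^+\\
&U_2\ar@{-}[r]&U_3\ar@{-}[r]&\cdots\ar@{-}[r]&U_{r-2}\ar@{-}[ur]\ar@{-}[dr]\\
U_1^-\ar@{-}[ur]&&&&&U_{r-1}^-}
\]
The two sides compare as follows.
\[
\begin{array}{|c|c|}\hline
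\text{Coulomb branch of }(G,\bfN)&\text{quiver variety of type }D_r^{(1)}\\\hline
\text{number of flavors}&\text{rank }r\\
\text{number of vertices of }Q&\text{level of the framing}\\
\text{positions of the flavors}&\text{coordinates of the weight}\\
\text{mass parameters}&\text{values of the moment map}\\
\text{fixed vertex}&\text{equal framings at the tips of a fork}\\
\text{fixed edge}&\text{framings at the tips differ by one}\\\hline
\end{array}
\]

\begin{theo}[Theorem \ref{thm:main}]
For a good theory, the Coulomb branch of $(G,\bfN)$ is isomorphic, as a Poisson variety and for all masses, to the affinization of the corresponding quiver variety of type $D$. The quiver variety is a resolved Coulomb branch in the sense of \cite{BFN18}. The quantized Coulomb branch algebra is isomorphic to the quantized quiver variety.
\end{theo}

Every quiver variety of type $D_r^{(1)}$ with dominant weight occurs, provided the framings at the two tips of each fork differ by at most one. For arbitrary dimension vectors, good or not, we deduce that the Coulomb branch has a symplectic resolution. The cycle with one vertex gives the type $D$ analogue of \cite{KN18}: the spherical symplectic reflection algebra \cite{EG02} of $S_N\ltimes\Gamma^N$, with $\Gamma$ binary dihedral, is a quantized Coulomb branch algebra for $Sp(2N)$. These algebras have no triangular decomposition. Their finite-dimensional simple modules can now be studied through \cite{Web24}, which expresses their dimensions by multiplicities of perverse sheaves.

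The proof has three steps. We first construct a Gelfand--Tsetlin type integrable system on the quiver variety, and prove that it is flat by an isotropy argument modelled on \cite{Gi01}. We then write the basic monopole operators as invariants of the quiver and compare the two varieties in codimension one over the base. This general strategy is due to \cite{BFN18} and is used in \cite{NT17}. Finally, we lift the isomorphism to quantizations using the uniqueness theorem of \cite{BK04,Lo12}. The two kinds of forks are the spherical varieties underlying the Friedberg--Jacquet and Bump--Friedberg periods, and our calculations at the forks were guided by the duality of \cite{BZSV24}.

Lu, Wang and Weekes \cite{LWW25} conjectured that, in finite type, Coulomb branches of quivers with involution come from fixed loci in affine Grassmannian slices. Quiver varieties of type $D$ occur as fixed loci in those of type $A$ \cite{HL14}, so our result is in line with their picture. We do not use fixed loci, and we allow cyclic quivers and arbitrary masses. The homomorphism of \cite{SSX25} has been extended to other theories in \cite{Wa26,SSX26}, and weight modules are studied in \cite{SSoX26}. Work of Finkelberg, Hanany and Nakajima on orthosymplectic quivers is announced in \cite{LWW25}.

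We do not treat the opposite half of mirror symmetry, which compares the Higgs branch of $(G,\bfN)$ with the Coulomb branch of the type $D$ quiver. It would also be interesting to have a K-theoretic version with multiplicative quiver varieties. Our arguments use a contracting $\CC^\times$-action, which is not available there.

\section{Coulomb branches}

\subsection{The BFN construction}
Let $G$ be a connected complex reductive group with maximal torus $T$ and Weyl group $\sW$. Let $F$ be a torus and $\bfN$ a representation of $G\times F$. Write $\ft$ and $\fp$ for the Lie algebras of $T$ and $F$, and put
\[
S=\CC[\ft\times\fp],\qquad \fc=(\ft\times\fp)/\sW .
\]
For a $\CC[\fc]$-module $M$ we write $\widetilde M=S\otimes_{\CC[\fc]}M$. We assume that no $T\times F$-weight of $\bfN$ is a scalar multiple of a root.

The quantized Coulomb branch algebra of $(G\times F,\bfN)$ \cite{BFN18} is graded by $X_*(F)$, and we write it as $\bigoplus_\gamma\cA^\gamma_\hbar$. The summand $\cA_\hbar=\cA_\hbar^0$ is the quantized Coulomb branch algebra of $(G,\bfN)$ with masses in $\fp$. We drop the subscript $\hbar$ for the specialization $\hbar=0$, and set
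\[
\MC=\operatorname{Spec}\cA,\qquad \MC^\gamma=\operatorname{Proj}\bigoplus_{i\ge0}\cA^{i\gamma}.
\]
The variety $\MC$ is normal and flat over $\fc$.

Let $\Diff_\hbar$ be the algebra of difference operators $\sum_\nu f_\nu d_\nu$, where $\nu\in X_*(T\times F)$, the $f_\nu$ are in the fraction field of $S[\hbar]$, and $d_\nu f(t)=f(t+\hbar\nu)d_\nu$. By \cite[\S5]{BFN18} there are algebra embeddings
\[
\bigoplus_\gamma\cA_\hbar^\gamma\subset\cA_\hbar(G\times F,0)\subset\Diff_\hbar^{\sW}.
\]
As in \cite{BFN18,SSX25}, loop rotation acts on $\bfN$ with weight $\frac12$. Put
\[
\Eu_\nu=\prod_\chi\ \prod_{0\le j<-\langle\chi,\nu\rangle}\bigl(\chi-(j+\tfrac12)\hbar\bigr),
\]
where $\chi$ runs over the weights of $\bfN$ with multiplicity. An \emph{affine root} is a function $\alpha+j\hbar$ with $\alpha$ a root and $j\in\ZZ$. The next lemma is a form of the gluing description in \cite{Te21}.

\begin{lem}\label{lem:loc}
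Regard $\widetilde{\cA^\gamma_\hbar}$ as a left $S[\hbar]$-submodule of $\Diff_\hbar$, and let $\nu$ run over the cocharacters lying above $\gamma$.
\begin{enumerate}
\item After inverting all $\Eu_\nu$, it agrees with the corresponding module for $\bfN=0$.
\item After inverting all affine roots, it has basis $\Eu_\nu d_\nu$.
\item It is the intersection of these two localizations.
\end{enumerate}
The same statements hold at $\hbar=0$.
\end{lem}

\begin{proof}
This module is the torus-equivariant homology of the BFN space. It is free, with one basis element for each Iwahori orbit in the affine Grassmannian. By localization, the coefficient of $d_{\nu'}$ in any basis element lies in $\Eu_{\nu'}S[\hbar]$ once affine roots are inverted. The basis element indexed by $\nu$ has leading term $\Eu_\nu d_\nu$ divided by the product of the tangent weights of the orbit. These weights are affine roots and do not depend on $\bfN$. Triangularity gives (1) and (2). The $\Eu_\nu$ are coprime to the affine roots, so freeness gives (3).
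\end{proof}

\begin{lem}\label{lem:even}
The algebra $\bigoplus_\gamma\cA^\gamma_\hbar$ has an anti-involution which preserves each summand, fixes $\CC[\fp]$, sends $\hbar$ to $-\hbar$, and is the identity modulo $\hbar$.
\end{lem}

\begin{proof}
Let $*$ be the anti-involution of $\Diff_\hbar\rtimes\sW$ that fixes $S$ and all $d_\nu$, with $\hbar^*=-\hbar$ and $w^*=\operatorname{sgn}(w)w^{-1}$. Let $\delta$ be the product of the positive roots, and put $\iota(f)=\delta^{-1}f^*\delta$ for $f\in\Diff_\hbar$. The element $\Eu_\nu d_\nu$ is fixed by $*$. Hence $\iota$ preserves the module in Lemma \ref{lem:loc}(2), and it remains to treat $\bfN=0$.

Let $e$ and $e_-$ be the trivial and sign idempotents of $\sW$. Let $\mathbb H$ be the extended affine nil-Hecke algebra. It is generated by $S[\hbar]$, the $d_\nu$, the group $\sW$, and the elements $\partial_\beta=\beta^{-1}(1-s_\beta)$ for affine roots $\beta$. The algebra $\cA_\hbar(G\times F,0)$ consists of the invariant $f$ with $fe\in\mathbb H$; see \cite{KK86,Gi18}. We have $s_\beta^*=-s_{\beta^*}$, so $\partial_\beta^*=\partial_{\beta^*}$ and $\mathbb H^*=\mathbb H$. Thus $fe\in\mathbb H$ implies $f^*e_-\in\mathbb H$. Since $\delta^{-1}e_-$ is a multiple of the longest Demazure operator,
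\[
\iota(f)e=(\delta^{-1}e_-)(f^*e_-)\delta\in\mathbb H.\qedhere
\]
\end{proof}

\subsection{Cyclic quivers with a reflection}
From now on $(G,\bfN)$ is the theory of the introduction. We call $0$ the left end and $n$ the right end. If $n=0$, at least one end is a fixed edge, and we take it to be the right end. The algebra $\cA_\hbar$ is unchanged when a summand of $\bfN$ is dualized \cite[\S6(viii)]{BFN18}. So the orientation of $Q$ is immaterial, and the framings at $k$ and $\tau k$ in \cite{SSX25} may be merged into one space $W_k$.

Let $v_k=\dim V_k$ and $w_k=\dim W_k$. List the positions of the $r$ flavors as $\mu_1\le\dots\le\mu_r$, with $k$ occurring $w_k$ times.

\begin{defin}\label{def:good}
For $0\le k<n$ put $q_k=v_{k+1}-v_k+w_0+\dots+w_k$. The theory is \emph{good} if $r\ge3$ and
\[
1\le q_0\le q_1\le\dots\le q_{n-1}\le r-1 .
\]
We also set $q_{-1}=1$ and $q_n=r-1$.
\end{defin}

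The inequalities say that $w_k+v_{k-1}+v_{k+1}\ge2v_k$ for $0<k<n$, and, when $n\geq1$, that $w_0+v_1>v_0$ and $w_n+v_{n-1}>v_n$.

Take $F=(\CC^\times)^{r+1}$, with coordinates $m_1,\dots,m_r,c$ on $\fp$. Let $X_k$ be the set of $T$-weights of $V_k$, except that we add $c$ to each element of $X_n$ if the right end is a fixed vertex. We let $F$ scale the summands of $\bfN$ so that the weights are
\begin{equation}\label{eq:weights}
\begin{array}{ll}
x-m_l&(x\in X_{\mu_l}),\\
x'-x&(x\in X_k,\ x'\in X_{k+1}),\\
x+x'&(\{x,x'\}\subset X_0,\ x\ne x'),\text{ for a fixed edge on the left},\\
x+x'-2c&(\{x,x'\}\subset X_n,\ x\ne x'),\text{ for a fixed edge on the right}.
\end{array}
\end{equation}
None of them is a multiple of a root, and those that are nonzero on $\ft$ are pairwise non-proportional. The only weight vanishing on $\ft$ is $-2c$, which occurs when $Q$ has a single vertex. Put
\[
V_k(z)=\prod_{x\in X_k}(z-x),\qquad W_k(z)=\prod_{\mu_l=k}(z-m_l).
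\]
Then $\fc$ is the affine space of tuples $(m,c,V_0(z),\dots,V_n(z))$. Here $V_0$ is even in $z$ at a fixed left vertex, and $V_n$ is even in $z-c$ at a fixed right vertex.

\subsection{Monopole operators in codimension one}
Set $\hbar=0$ and write $y^\nu$ for $d_\nu$. For $x\in X_k$, let $\epsilon_x$ be the corresponding coordinate cocharacter, so that $\langle x,\epsilon_x\rangle=1$. Put $y_x=y^{\epsilon_x}$ and $\Eu^\pm_x=\Eu_{\pm\epsilon_x}$. At a fixed left vertex, for instance, $y_{-x}=y_x^{-1}$, and $\epsilon_x$ is the coroot of $2x$.

The \emph{walls} in $\ft\times\fp$ are the root hyperplanes and the \emph{matter walls} $\chi=0$, where $\chi$ is a weight in \eqref{eq:weights} that is nonzero on $\ft$. Let $\fc^\bullet\subset\fc$ be the image of the set of points lying on at most one wall. A superscript $\bullet$ denotes the preimage of $\fc^\bullet$.

\begin{lem}\label{lem:codim1}
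Let $\fq\subset S$ be a prime of height one. The $S_\fq$-algebra $\widetilde\cA_\fq$ is generated by the elements $\Eu_x^\pm y_x^{\pm1}$ together with
\begin{enumerate}
\item $(y^{\alpha^\vee}-1)/\alpha$, if $\fq$ is generated by a root $\alpha$;
\item $(y_xy_{x'})^{\pm1}$, if $\fq$ defines a matter wall $x'-x=0$;
\item $(y_x/y_{x'})^{\pm1}$, if $\fq$ defines a matter wall $x+x'=0$ or $x+x'=2c$.
\end{enumerate}
The variety $\MC^\bullet$ is smooth and symplectic over $\fp$, and is smooth over $\fc$ outside a subset of codimension two. Its fibers over $\fc^\bullet$ are irreducible away from the matter walls. Over a matter wall $\chi=0$ they have the two components $\Eu_x^\pm y_x^{\pm1}=0$, for any $x$ with $\langle\chi,\epsilon_x\rangle\ne0$.
\end{lem}

\begin{proof}
Away from the matter walls, Lemma \ref{lem:loc}(1) reduces us to $\bfN=0$. By \cite{BFM05}, $\widetilde\cA$ is then obtained from $S[y^\nu]$ by adjoining the fractions in (1), and $\MC$ is the product of $\fp$ with the universal centralizer of $G^\vee$. This is smooth over $\fc$ and symplectic over $\fp$. Its fibers are connected, because $G^\vee$, and hence each of its Levi subgroups, has connected center.

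Near a point lying on the single wall $\chi=0$, the map $\ft\times\fp\to\fc$ is \'etale. By Lemma \ref{lem:loc}(2), the algebra is generated by the units $y^\nu$ with $\langle\chi,\nu\rangle=0$ and by two elements $\xi=y^{\nu_1}$, $\xi'=\chi y^{-\nu_1}$, where $\langle\chi,\nu_1\rangle=1$. The relation is $\xi\xi'=\chi$, and $d\chi\wedge d\xi/\xi=d\xi'\wedge d\xi$. All assertions follow.
\end{proof}

We denote the relative symplectic form by $\omega_C$. Up to sign it is $\sum dx\wedge dy_x/y_x$, summed over a set of coordinates $x$ on $\ft$.

\section{Quiver varieties of type $D$}

Assume that the theory is good. For $1\le l\le r$ put $\lambda_l=\#\{0\le k<n: q_k<l\}$, so that $\lambda_1=0$ and $\lambda_r=n$. A \emph{site} is a pair $(j,k)$ with $0\le k\le n$ and $q_{k-1}\le j\le q_k$. Equivalently, $1\le j\le r-1$ and $\lambda_j\le k\le\lambda_{j+1}$. The sites form a path from $(1,0)$ to $(r-1,n)$, with steps
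\[
(l-1,\lambda_l)\to(l,\lambda_l)\quad(1<l<r),\qquad (q_k,k)\to(q_k,k+1)\quad(0\le k<n).
\]
The sites with second coordinate $k$ form \emph{row} $k$. Writing $t_+=\max(t,0)$, define
\[
e_l(j,k)=\begin{cases}(\mu_l-k)_+&l\le j,\\ (k-\mu_l)_+&l>j,\end{cases}
\qquad u_j=v_k+\sum_{l=1}^re_l(j,k)\quad\text{for a site }(j,k).
\]
Replacing $k$ by $k+1$ changes the last expression by $q_k-j$, so $u_j$ does not depend on $k$. We have
\begin{equation}\label{eq:udiff}
u_1=v_0+\mu_1,\quad u_l-u_{l-1}=\mu_l-\lambda_l\ \ (1<l<r),\quad u_{r-1}=v_n+n-\mu_r .
\end{equation}

Let $U_j$ be a vector space of dimension $u_j$. Fix decompositions
\[
U_1=U_1^+\oplus U_1^-,\qquad U_{r-1}=U_{r-1}^+\oplus U_{r-1}^-,
\]
with $\dim U_1^-=\lfloor v_0/2\rfloor$ and $\dim U_{r-1}^-=\lfloor v_n/2\rfloor$. Let $\sigma$ and $\sigma'$ be the involutions with these eigenspaces. The spaces $U_1^\pm,U_2,\dots,U_{r-2},U_{r-1}^\pm$ sit at the vertices of $D_r^{(1)}$, where $D_3^{(1)}=A_3^{(1)}$. Let $G_U$ be the product of their general linear groups.

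\begin{defin}\label{def:mirror}
Let $R$ be the space of the following data:
\begin{itemize}
\item maps $C_l\colon U_{l-1}\to U_l$ for $1<l<r$;
\item vectors $a_k\in U_{q_k}$ for $0\le k<n$;
\item if the left end is a fixed edge, a vector $a_{-1}$, lying in $U_1^+$ when $v_0$ is odd and in $U_1^-$ when $v_0$ is even;
\item if the right end is a fixed edge, a vector $a_n\in U_{r-1}^\pm$, by the same rule applied to $v_n$.
\end{itemize}
\end{defin}

This is the representation space of a framed quiver of type $D_r^{(1)}$. Note that an unrestricted vector in $U_1$ or $U_{r-1}$ frames both tips of the fork. Let $D_l$ and $b_k$ be the dual variables on $T^*R$. At a fixed vertex the missing $a$ and $b$ are taken to be zero.

The moment map equations for $G_U$ are equivalent to the existence of operators $B_{j,k}\in\operatorname{End}(U_j)$, one for each site, such that
\begin{gather}
B_{l-1,\lambda_l}=m_l+D_lC_l,\qquad B_{l,\lambda_l}=m_l+C_lD_l\qquad(1<l<r),\label{eq:o}\\
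B_{q_k,k+1}=B_{q_k,k}+a_kb_k\qquad(0\le k<n),\label{eq:x}\\
B_{1,0}^{\rm diag}=m_1\sigma+a_{-1}b_{-1},\qquad
B_{r-1,n}^{\rm diag}=c+(m_r-c)\sigma'-a_nb_n .\label{eq:fork}
\end{gather}
Here ``diag'' means the block diagonal part. The $B_{j,k}$ are uniquely determined. The moment map takes the value $m_2\mp m_1$ at $U_1^\pm$, the value $m_{j+1}-m_j$ at $U_j$, and the values $m_r-m_{r-1}$ and $2c-m_r-m_{r-1}$ at $U^+_{r-1}$ and $U^-_{r-1}$. Thus $\fp$ is the full space of deformation parameters.

The equations have a \emph{reversal symmetry}: read the path backwards, exchange $C_l$ with $D_l$, replace each $a_k$ by $-a_k$, and subtract $c$ from every $B_{j,k}$ and $m_l$. So calculations at the left end also apply to the right end.

Fix a generic stability condition. Let $\fM\to\fp$ be the quotient by $G_U$ of the set of stable solutions. It is smooth over $\fp$, has a relative symplectic form $\omega$, and is projective over an affine cone. We give linear functions on $T^*R$ degree $1$ and linear functions on $\fp$ degree $2$. Put $\cQ=\Gamma(\fM,\mathcal O)$.

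Quantum Hamiltonian reduction of the Weyl algebra of $T^*R$, with the symmetrically ordered moment map, gives a sheaf of $\CC[\fp][[\hbar]]$-algebras on $\fM$; see \cite{Lo12,BL21}. The \emph{quantized quiver variety} $\cQ_\hbar$ is the span of its homogeneous global sections, where $\deg\hbar=2$.

\begin{lem}\label{lem:dim}
The variety $\fM$ is nonempty and irreducible, of relative dimension $2\rk G$ over $\fp$.
\end{lem}

\begin{proof}
Consider the weight attached to the dimension vectors. By \eqref{eq:udiff}, its value on the simple coroot at $U_j$ is $\mu_{j+1}-\mu_j$. At $U_1^+$ the value is $\mu_2-\mu_1$. At $U_1^-$ it is $\mu_1+\mu_2$ for a fixed vertex and $\mu_1+\mu_2+1$ for a fixed edge. The right fork is symmetric. So the weight is dominant. The level is positive, so this weight occurs in the integrable module defined by the framing \cite[Proposition 12.5]{Kac90}. Hence $\fM$ is nonempty \cite{Na98}. It is connected by \cite{CB01}.

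Half the relative dimension is $\dim R-\dim G_U$, which equals
\[
\sum_{0\le k<n}u_{q_k}-\frac12\sum_{1<l<r}(\mu_l-\lambda_l)^2
\]
plus one term for each end. The left term is the dimension of the space of $a_{-1}$ minus $\frac12(\dim U_1^+-\dim U_1^-)^2$. This is $-\frac12\mu_1^2$ for a fixed vertex and $\frac12v_0-\frac12\mu_1^2$ for a fixed edge. Averaging the formulas for $u_{q_k}$ at the sites $(q_k,k)$ and $(q_k,k+1)$ gives
\[
\sum_{0\le k<n}u_{q_k}=\frac12\sum_{0\le k<n}(v_k+v_{k+1})+\frac12\sum_{l=1}^r(\mu_l-\lambda_l)^2 .
\]
All the squares cancel, and what remains is $\rk G$.
\end{proof}

\begin{eg}[Type AIII]
Take a linear quiver with a reflection, with orbits $0,\dots,n-1$ and $r'$ flavors. Add a fixed vertex $n$ with $V_n=0$ and $w_n=2$. This does not change $(G,\bfN)$. We get $u_j=0$ for $j\ge r'$, so the mirror has finite type $D_{r'}$. For example, let $G=GL(V)$ and $\bfN=\wedge^2V\oplus V^{\oplus w}$, with $w>v=\dim V$. Then $u_j=\min(v,w-j)$ for $j\leq w$, with one framing vector in $U_{w-v}$ and one at a tip of the fork.
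\end{eg}

\begin{eg}[Jordan quiver]\label{eg:jordan}
If $Q$ has one vertex, then $G=Sp(V)$ and $\bfN=\wedge^2V\oplus V^{\oplus r}$, with $\dim V=2N$. The mirror has dimension $N$ at the four tips, dimension $2N$ elsewhere, and a one-dimensional framing at one tip. For a suitable stability condition, its central fiber is the Hilbert scheme of $N$ points on the resolved Kleinian surface of type $D_r$.
\end{eg}

\section{Main Results}

\begin{theo}\label{thm:main}
Suppose that $(G,\bfN)$ is good.
\begin{enumerate}
\item There is an isomorphism $\cA\cong\cQ$ of Poisson $\CC[\fp]$-algebras.
\item For some $\gamma\in X_*(F)$, it lifts to an isomorphism $\MC^\gamma\cong\fM$.
\item It lifts to an isomorphism $\cA_\hbar\cong\cQ_\hbar$ of $\CC[\fp][\hbar]$-algebras.
\end{enumerate}
These isomorphisms specialize to the fiber over every point of $\fp$.
\end{theo}

The proof occupies Sections \ref{sec:I} and \ref{sec:II}. We first draw some consequences.

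\begin{cor}
Consider a nonempty quiver variety of type $D_r^{(1)}$ with nonzero framing and dominant weight. Suppose that the framings at the two tips of each fork differ by at most one. Then it is a resolved Coulomb branch, and its quantization is a quantized Coulomb branch algebra.
\end{cor}

\begin{proof}
The framing determines $n$, the $q_k$, and the types of the ends. Label the tips of each fork so that the weight at $+$ is at most the weight at $-$. Put $v_0=2\dim U_1^-+1$ if $U_1^+$ has the larger framing, and $v_0=2\dim U_1^-$ otherwise. Define $v_n$ likewise, and define the $\mu_l$ by \eqref{eq:udiff}. The formulas for the weight in Lemma \ref{lem:dim} give $0\le\mu_1\le\dots\le\mu_r\le n$.

Now put $v_k=u_j-\sum_le_l(j,k)$ for any site $(j,k)$. By \eqref{eq:udiff}, this is independent of $j$ and agrees with the values of $v_0$ and $v_n$ above. It is nonnegative by the first assertion of Lemma \ref{lem:frozen}, whose proof uses only \eqref{eq:udiff}--\eqref{eq:fork}. The resulting theory is good and has the given mirror.
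\end{proof}

\begin{cor}
For arbitrary $V_k$, $W_k$ and masses, the Coulomb branch of $(G,\bfN)$ is Zariski locally isomorphic to the affinization of a deformed quiver variety of affine type $D$. For some $\gamma$, the fibers of $\MC^\gamma\to\fp$ are symplectic resolutions of the fibers of $\MC\to\fp$.
\end{cor}

\begin{proof}
Adding enough flavors at each vertex makes the theory good. By Lemma \ref{lem:loc}, away from the new matter walls this only multiplies $\MC$ and $\MC^\gamma$ by the space of new masses. Any given point avoids the new walls when these masses are general. Apply Theorem \ref{thm:main}.
\end{proof}

\begin{cor}
Let $r\geq4$ and $N\ge2$, and let $\Gamma\subset SL_2$ be binary dihedral of order $4(r-2)$. After a linear change of parameters, the spherical symplectic reflection algebra of $S_N\ltimes\Gamma^N$ is isomorphic to the quantized Coulomb branch algebra of
\[
G=Sp(2N),\qquad\bfN=\wedge^2\CC^{2N}\oplus(\CC^{2N})^{\oplus r}.
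\]
\end{cor}

\begin{proof}
The spherical algebra is $\cQ_\hbar$ for Example \ref{eg:jordan}, by \cite{EGGO07} and \cite[\S6]{Lo12}.
\end{proof}

\begin{rem}
Specialize $\hbar=1$ and fix $\zeta\in\fp$. The theorem gives the quantized quiver variety a Gelfand--Tsetlin subalgebra $\CC[\ft]^\sW$, over which it is free. The description of Gelfand--Tsetlin modules in \cite[\S4]{Web24} therefore applies, and reads as follows.

For $t\in\ft$, let $G_t$ be the centralizer of $\exp(2\pi it)$, and let $\bfN_t$ be the sum of the weight spaces with $\chi(t,\zeta)\in\frac12+\ZZ$. Define $P_t\subset G_t$ and $\bfN_t^+\subset\bfN_t$ by $\alpha(t)\ge0$ and $\chi(t,\zeta)>0$. Let $\mathcal L_t$ be the direct image of the constant sheaf under $G_t\times^{P_t}\bfN_t^+\to\bfN_t$. Let $t$ run over a coset of $X_*(T)$. The simple Gelfand--Tsetlin modules supported on this coset correspond to the simple perverse sheaves occurring in the $\mathcal L_t$. The generalized weight space at $t$ has dimension equal to the total multiplicity of that sheaf in $\mathcal L_t$. Every finite-dimensional simple module is of this kind.
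\end{rem}

\begin{rem}
Suppose that $Q$ is simply-laced and $\tau$ fixes no vertex. Composing Theorem \ref{thm:main}(3), at $c=0$, with the homomorphism of \cite{SSX25} maps a shifted twisted Yangian of finite or affine type AIII to a quantized quiver variety of type $D$, over $\CC(\hbar)$.
\end{rem}

\section{The isomorphism (I)}\label{sec:I}

In this section we construct a flat morphism $\pi\colon\fM\to\fc$ and lift it to a morphism $\Phi\colon\fM\to\MC$.

\subsection{The integrable system}

\begin{lem}\label{lem:frozen}
If the $m_l$ are distinct, then $\dim\ker(B_{j,k}-m_l)\ge e_l(j,k)$ at every site. There is a morphism $\pi\colon\fM\to\fc$ over $\fp$ such that
\begin{equation}\label{eq:charpoly}
\det(z-B_{j,k})=V_k(z)\prod_l(z-m_l)^{e_l(j,k)} .
\end{equation}
\end{lem}

\begin{proof}
By reversal symmetry we may assume $l\le j$. Start at the site $(l,\lambda_l)$. If $l>1$, then $\ker C_lD_l$ has dimension at least $u_l-u_{l-1}=\mu_l-\lambda_l$. If $l=1$, let $B^{-+}\colon U_1^+\to U_1^-$ and $B^{+-}$ be the off-diagonal blocks of $B_{1,0}$. Then
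\begin{equation}\label{eq:forkker}
U_1^+\cap\ker B^{-+}\cap\ker b_{-1}\subset\ker(B_{1,0}-m_1),
\end{equation}
and the left side has dimension at least $\mu_1$, by the parity rule for $a_{-1}$. Now move along the path. A step \eqref{eq:o} with index different from $l$ preserves the dimension of the $m_l$-eigenspace. A step \eqref{eq:x} lowers it by at most one. This proves the inequality.

It follows that the product in \eqref{eq:charpoly} divides the determinant on a dense open subset, hence everywhere. The quotient is monic of degree $v_k$. It is independent of $j$, because
\[
\det(z-B_{l,k})=(z-m_l)^{\mu_l-k}\det(z-B_{l-1,k})\qquad(k=\lambda_l).
\]
At a fixed left vertex the quotient is $\det(z^2-m_1^2-B^{-+}B^{+-})$, which is even. The right end is symmetric.
\end{proof}

\begin{prop}\label{prop:flat}
The morphism $\pi$ is flat and surjective.
\end{prop}

\begin{proof}
We show first that $\pi^{-1}(0)$ is isotropic. On this fiber $m=c=0$ and all $B_{j,k}$ are nilpotent. Number the sites consecutively by $i$. Let $Z$ be the variety of stable solutions together with a complete flag $\mathcal F_i$ at each site, such that $B_i$ is strictly triangular for $\mathcal F_i$. Then $Z$ surjects onto $\pi^{-1}(0)$.

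Each of the following configuration spaces has finitely many orbits:
\begin{itemize}
\item a map $U\to U'$ and a flag in each space, under $GL(U)\times GL(U')$;
\item a vector and two flags in $U$, under $GL(U)$;
\item a flag in $U^+\oplus U^-$ and a vector in one summand, under $GL(U^+)\times GL(U^-)$.
\end{itemize}
The first case is the Bruhat decomposition of matrices. The others follow from the classification of triple flag varieties of finite type \cite[Theorem 2.2]{MWZ99}: they are covered by the types $S$ and $E^{(b)}$.

Stratify $Z$ by smooth subvarieties on which the orbit attached to every step and to each end is constant. Take a tangent vector to a stratum. It moves $\mathcal F_i$ by an element $\eta_i\in\mathfrak{gl}/\mathfrak b_i$, where $\mathfrak b_i$ stabilizes $\mathcal F_i$. The number $h_i=\tr(B_i\eta_i)$ is well defined. We evaluate the Liouville form $\sum\tr(D_l\,dC_l)+\sum b_k\,da_k$ on this tangent vector.

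At a step \eqref{eq:o} from $i$ to $i+1$, we have $dC=\xi'C-C\xi$, where $\xi$ and $\xi'$ represent $\eta_i$ and $\eta_{i+1}$. So $\tr(D\,dC)=h_{i+1}-h_i$. At a step \eqref{eq:x}, we have $da=\xi a$, where $\xi$ represents both $\eta_i$ and $\eta_{i+1}$. So $b\,da=h_{i+1}-h_i$. At the left end, $\eta_1$ is represented by a block diagonal $\xi$ with $da_{-1}=\xi a_{-1}$, and \eqref{eq:fork} gives $b_{-1}da_{-1}=h_1$. The right end likewise contributes minus the last $h_i$. The sum is zero. Thus $\omega$ pulls back to zero on every stratum, and $\pi^{-1}(0)$ is isotropic by generic smoothness.

By Lemma \ref{lem:dim}, $\dim\pi^{-1}(0)\le\rk G=\dim\fM-\dim\fc$. Under the scaling action every point of $\fM$ has a limit in $\pi^{-1}(0)$, so the same bound holds for all fibers. Both varieties are smooth, so $\pi$ is flat. Its image is open, stable under scaling, and contains $0$. Hence it is all of $\fc$.
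\end{proof}

\subsection{Spectral projectors}
We work over a general point of $\ft\times\fp$. Identities proved there hold in $\operatorname{Frac}(S)\otimes_{\CC[\fc]}\cQ$. By Lemma \ref{lem:frozen}, every $B_{j,k}$ is then semisimple, and each $x\in X_k$ is a simple eigenvalue.

Within a row we write $B$ for $B_{j,k}$ and $p_x$ for its spectral projector, the site being determined by the space on which it acts. Put
\[
\sC_k=C_{q_k}\cdots C_{q_{k-1}+1},\qquad \sD_k=D_{q_{k-1}+1}\cdots D_{q_k},\qquad M_j(z)=\prod_{l\le j}(z-m_l).
\]
The maps $\sC_k$ and $\sD_k$ intertwine the operators $B$ in row $k$. Their product, in either order, is the polynomial $M_{q_k}/M_{q_{k-1}}$ evaluated at $B$. At fixed edges we use the notation
\[
V_{-1}(x)=\prod_{x'\in X_0\setminus\{x\}}(x+x'),\qquad V_{n+1}(x)=\prod_{x'\in X_n\setminus\{x\}}(x+x'-2c),
\]
for $x\in X_0$ and $x\in X_n$ respectively. Finally, let $W_{\le k}=W_0\cdots W_k$, with $W_{\le-1}=1$.

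\begin{lem}\label{lem:ports}
For $x\in X_k$ we have
\[
b_{k-1}p_xa_{k-1}=\frac{V_{k-1}(x)M_{q_{k-1}}(x)}{V_k'(x)W_{\le k-1}(x)},\qquad
b_kp_xa_k=-\frac{V_{k+1}(x)W_{\le k}(x)}{V_k'(x)M_{q_k}(x)} .
\]
The first formula is omitted at a fixed left vertex, and the second at a fixed right vertex.
\end{lem}

\begin{proof}
For $0\le k<n$, equations \eqref{eq:x} and \eqref{eq:charpoly} give
\begin{align*}
1+b_k(z-B_{q_k,k+1})^{-1}a_k&=\bigl(1-b_k(z-B_{q_k,k})^{-1}a_k\bigr)^{-1}\\
&=\frac{\det(z-B_{q_k,k})}{\det(z-B_{q_k,k+1})}=\frac{V_k(z)M_{q_k}(z)}{V_{k+1}(z)W_{\le k}(z)} .
\end{align*}
Taking residues proves all cases except those at fixed edges.

Suppose that the left end is a fixed edge. Abbreviate $a=a_{-1}$, $b=b_{-1}$, $m=m_1$, $V=V_0$, and let $B^\circ=B_{1,0}-ab$. The diagonal blocks of $B^\circ$ are $\pm m$, so $(B^\circ)^2$ is block diagonal. Write $a\in U_1^s$ with $s=\pm1$, and put $\varepsilon=(1+s)/2$. There are even functions $E$ and $h$ such that
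\[
\det(z-B^\circ)=(z-m)^{\mu_1+\varepsilon}E(z),\qquad b(z-B^\circ)^{-1}a=(z+sm)h(z).
\]
The rank one determinant formula gives
\[
V(z)=(z-m)^\varepsilon E(z)\bigl(1-(z+sm)h(z)\bigr),\qquad bp_xa=\frac{(x-m)^\varepsilon E(x)}{V'(x)} .
\]
If $v_0$ is even, then $s=-1$ and $2zE=(z+m)V(z)+(z-m)V(-z)$. If $v_0$ is odd, then $s=1$ and $2zE=V(z)-V(-z)$. Since $V(x)=0$ and $V(-x)=(-1)^{v_0}2xV_{-1}(x)$, both cases give
\[
bp_xa=(x-m)V_{-1}(x)/V'(x).
\]
The right end follows by reversal.
\end{proof}

We also need three identities for products of projectors. For $x\in X_k$ and $x'\in X_{k+1}$, equation \eqref{eq:x} gives
\begin{equation}\label{eq:div1}
p_{x'}a_kb_kp_x=(x'-x)p_{x'}p_x,\qquad p_xa_kb_kp_{x'}=(x'-x)p_xp_{x'} .
\end{equation}
At a fixed left edge, \eqref{eq:fork} reads $\sigma B+B\sigma=2m_1\pm2a_{-1}b_{-1}$. Hence, for distinct $x,x'\in X_0$,
\begin{equation}\label{eq:div2}
p_xa_{-1}b_{-1}p_{x'}=\pm\tfrac12(x+x')\,p_x\sigma p_{x'} .
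\end{equation}
At a fixed right edge, for distinct $x,x'\in X_n$,
\begin{equation}\label{eq:div3}
p_xa_nb_np_{x'}=\pm\tfrac12(x+x'-2c)\,p_x\sigma'p_{x'} .
\end{equation}
By \eqref{eq:charpoly}, the denominator of $p_x$ is a product of roots and factors $x-m_l$. So these identities give divisibility statements in $\widetilde\cQ_\fq$ for all other primes $\fq$ of height one.

\subsection{Monopole operators}
At a fixed left vertex put $\phi=\sigma B-m_1=m_1-B\sigma$. Then
\begin{equation}\label{eq:phi}
\phi B=-B\phi,\qquad \phi^2=m_1^2-B^2 .
\end{equation}
At a fixed right vertex put $\phi'=\sigma'(B-c)-(m_r-c)$. Define
\begin{equation}\label{eq:gk}
g_k^+(z)=b_k\sC_k(z-B)^{-1}a_{k-1},\qquad g_k^-(z)=b_{k-1}(z-B)^{-1}\sD_ka_k .
\end{equation}
In \eqref{eq:gk}, the vectors that are missing at a fixed vertex are replaced by
\[
a_{-1}=\phi\sD_0a_0,\quad b_{-1}=b_0\sC_0\phi,\qquad a_n=\phi'\sC_na_{n-1},\quad b_n=b_{n-1}\sD_n\phi' .
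\]

\begin{lem}
The series $P_k^\pm(z)=V_k(z)g_k^\pm(z)$ are polynomials with coefficients in $\cQ$.
\end{lem}

\begin{proof}
Their coefficients at $z=\infty$ are invariants, so it suffices to show that $g_k^\pm$ has no pole at any $m_l$ over a general point. The resolvent may be moved to any site in row $k$. So we may assume that $m_l$ is an eigenvalue at every site of the row. Up to reversal, this means $l\le q_{k-1}$ and $\mu_l>k$. Let $p$ be the projector for $m_l$ at the first site of the row. We show that $b_{k-1}p=0$. The identity $pa_{k-1}=0$ follows by transposing the argument.

If $k>0$, the eigenspace at the preceding site is larger by one dimension. Its intersection with $\ker b_{k-1}$ is contained in the image of $p$, so the two are equal. If $k=0$, then $l=1$. For a fixed edge the inclusion \eqref{eq:forkker} is an equality. For a fixed vertex $\phi p=0$ by \eqref{eq:phi}, since $-m_1$ is not an eigenvalue.
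\end{proof}

For $x\in X_k$ put $P^\pm_x=P^\pm_k(x)\in\widetilde\cQ$. It is obtained from \eqref{eq:gk} by replacing the resolvent with $V_k'(x)p_x$.

\begin{prop}\label{prop:hom}
There is a homomorphism of $\CC[\fc]$-algebras $\cA\to\cQ$ under which $\Eu_x^\pm y_x^{\pm1}$ maps to $P_x^\pm/\kappa$, up to sign. Here $\kappa=-2c$ if $Q$ has one vertex, and $\kappa=1$ otherwise.
\end{prop}

\begin{proof}
\emph{Step 1: vertices that are not fixed.} Since $p_x$ has rank one, Lemma \ref{lem:ports} gives
\begin{align*}
P^+_xP^-_x&=V_k'(x)^2\,(b_{k-1}p_xa_{k-1})(b_kp_xa_k)\,\frac{M_{q_k}(x)}{M_{q_{k-1}}(x)}\\
&=-V_{k-1}(x)V_{k+1}(x)W_k(x)=\pm\Eu_x^+\Eu_x^- .
\end{align*}
Set $y_x=P_x^+/\Eu_x^+$. Then $P_x^-=\pm\Eu_x^-y_x^{-1}$.

\emph{Step 2: fixed vertices.} We treat the left end. Put $a=\sD_0a_0$, $b=b_0\sC_0$ and $f(x)=V_1(x)W_0(x)$. Then $P^+_x=V_0'(x)\,bp_x\phi a$ and $P_x^-=-P^+_{-x}$. Lemma \ref{lem:ports} gives
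\[
V_0'(x)\,bp_xa=\frac{f(x)}{m_1-x}.
\]
Together with \eqref{eq:phi}, this yields
\begin{equation}\label{eq:spprod}
P^+_xP^+_{-x}=f(x)f(-x)=\pm\kappa^2\Eu_x^+\Eu_x^- .
\end{equation}
Moreover $p_x\phi=m_1p_x-xp_x\sigma$, and $V_0'(x)p_x$ is regular along $x=0$. Therefore
\[
P_x^+\equiv f(x)\equiv\pm\kappa\Eu^+_x\pmod x
\]
in $\widetilde\cQ_{(x)}$. Set $y_x=\pm P_x^+/(\kappa\Eu_x^+)$, with the sign chosen so that
\begin{equation}\label{eq:longroot}
y_x\equiv1\pmod x .
\end{equation}
The sign is the same for all $x\in X_0$. By \eqref{eq:spprod} we have $y_xy_{-x}=\pm1$, and \eqref{eq:longroot} forces $y_xy_{-x}=1$.

If $Q$ has one vertex, then
\[
bp_x\phi a=\tr\bigl(\sC_0\phi\sD_0\cdot p_{-x}a_0b_0p_x\bigr),
\]
which is divisible by $c$ in $\widetilde\cQ_{(c)}$ by \eqref{eq:div3}. So $P^\pm_x/\kappa$ is regular at every prime of height one.

\emph{Step 3: the walls.} The elements $y_x$ define a $\sW$-equivariant homomorphism
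\[
\operatorname{Frac}(S)\otimes_{\CC[\fc]}\cA\longrightarrow\operatorname{Frac}(S)\otimes_{\CC[\fc]}\cQ .
\]
We claim that it maps $\widetilde\cA_\fq$ into $\widetilde\cQ_\fq$ for every prime $\fq$ of height one. Only the additional generators in Lemma \ref{lem:codim1} remain to be checked.

Let $\fq$ be generated by a root $\alpha$. All $y_x$ are then units. For a long symplectic root, use \eqref{eq:longroot}. Otherwise $\alpha=x-x'$ with $y_{x'}=s_\alpha(y_x)$. The operator $(1-s_\alpha)/\alpha$ preserves $S_\fq\otimes_{\CC[\fc]}\cQ$, so $(y_x/y_{x'}-1)/\alpha$ is regular.

Let $\fq$ be generated by $\chi=x'-x$, with $x\in X_k$ and $x'\in X_{k+1}$. Up to units, $P^\pm_xP^\pm_{x'}$ equals $\chi(y_xy_{x'})^{\pm1}$. On the other hand, $P^+_{x'}P^+_x$ contains the factor $p_{x'}a_kb_kp_x$, and $P^-_xP^-_{x'}$ contains $p_xa_kb_kp_{x'}$. Both are divisible by $\chi$, by \eqref{eq:div1}.

Let $\fq$ be generated by a weight $\chi=x+x'$ or $x+x'-2c$ defining a matter wall. Up to units, $P^+_xP^-_{x'}$ equals $\chi y_x/y_{x'}$. It is divisible by $\chi$, by \eqref{eq:div2} or \eqref{eq:div3}. The same holds with $x$ and $x'$ exchanged. This proves the claim.

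Taking $\sW$-invariants, each element of $\cA$ becomes a function on $\fM$ that is regular outside the preimage of a subset of codimension two in $\fc$. By Proposition \ref{prop:flat} this preimage has codimension two, so the function is regular everywhere.
\end{proof}

We obtain a morphism $\Phi\colon\fM\to\MC$ over $\fc$. Each $y_x$ is homogeneous on $\fM$. Its degree depends only on the vertex, and is zero at a fixed vertex. Combining the homological grading with the grading by $\pi_1(G\times F)$, we grade $\bigoplus_\gamma\cA^\gamma_\hbar$ so that $\Phi$ is equivariant.

\section{The isomorphism (II)}\label{sec:II}

\subsection{Proof of Theorem \ref{thm:main}(1)}

\begin{lem}\label{lem:flow}
Over a general point of $\fc$, the eigenvalues $x$ Poisson commute. Their Hamiltonian flows integrate to an action of $T^\vee$ on the fiber of $\pi$, for which $y^\nu$ has weight $\nu$.
\end{lem}

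\begin{proof}
Choose a site $(j,k)$ and $x\in X_k$. If $j>1$, then $B_{j,k}-m_j$ is the moment map for $GL(U_j)$ acting on the variables that precede this site. So the flow of $x$ applies $g=1+(t-1)p_x$ to these variables, where $t\in\CC^\times$. If $j=1$, then $m_2-B_{1,k}$ is the moment map for $GL(U_1)$ acting on the variables that follow the site, and the flow applies $g^{-1}$ to those.

In either case the characteristic polynomials are unchanged, and so are the functions $P^\pm$ of the other rows. In row $k$, formula \eqref{eq:gk} shows that $P^+_x$ is multiplied by $t$ and $P^-_x$ by $t^{-1}$, while the functions belonging to the other coordinates are unchanged.
\end{proof}

We fix the sign of $\omega$ so that the brackets $\{x,y^\nu\}$ agree with those of $\MC$. By the lemma, $x$ and $y_x$ are \'etale coordinates at a general point, and
\begin{equation}\label{eq:eta}
\omega=\Phi^*\omega_C+\eta,\qquad \eta=\sum\eta_{xx'}\,dx\wedge dx' .
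\end{equation}
In particular, $\omega$ and $\Phi^*\omega_C$ have the same top exterior power. Therefore $\Phi\colon\fM^\bullet\to\MC^\bullet$ is \'etale. By Lemma \ref{lem:codim1} and Proposition \ref{prop:flat}, it follows that $\pi$ is smooth outside a subset of codimension two in $\fM$.

\emph{The map $\Phi$ is birational.} A general fiber of $\pi$ has dimension $\rk G$ and maps equivariantly to $T^\vee$. So it is a disjoint union of copies of $T^\vee$, each mapped isomorphically. The number of copies is the degree of $\fc'\to\fc$, where $\fc'$ is the normalization of $\fc$ in $\CC(\fM)$.

The morphism $\fM\to\fc'$ is equidimensional with normal target, so it is open by Chevalley's criterion. Its image is stable under scaling and contains the vertex of the cone $\fc'$, so it is surjective. Thus every prime divisor of $\fc'$ is dominated by a prime divisor of $\fM$, along which $\pi$ is generically smooth. So $\fc'\to\fc$ is unramified in codimension one. By purity of the branch locus it is a finite \'etale cover of an affine space, hence an isomorphism.

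\emph{The image omits no divisor.} We now know that $\fM^\bullet\to\MC^\bullet$ is an open embedding. Its image contains the general fiber over $\fc$, and it meets every fiber over $\fc^\bullet$ because $\pi$ is surjective. By Lemma \ref{lem:codim1}, it remains to show that it meets both components over a general point of a matter wall.

A matter wall dominates $\fp$, and over a general point of $\fp$ every solution of the moment map equations is stable. There the transposition
\[
C_l\leftrightarrow D_l^t,\qquad a_k\leftrightarrow b_k^t
\]
acts on $\fM$. It replaces each $B_{j,k}$ by its transpose, so it preserves $\pi$. It exchanges $P_x^+$ and $P_x^-$ up to sign, and hence exchanges the two components. Since the image meets one of them, it meets both.

Thus $\Phi$ is an isomorphism outside subsets of codimension two on both sides. Both varieties are normal, so $\cA\cong\cQ$.

\emph{The map $\Phi$ is Poisson.} The form $\eta$ in \eqref{eq:eta} is closed, so its coefficients do not depend on the $y_x$. It is therefore pulled back from a rational relative $2$-form on $\fc/\fp$. That form is regular, because $\eta$ is regular on $\fM^\bullet$ and $\pi$ is generically smooth over every divisor. It is homogeneous of degree $2$. But nonzero regular relative $2$-forms on $\fc/\fp$ have degree at least $4$. Hence $\eta=0$. \qed

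\medskip
We have identified $\Phi$ with the affinization map of $\fM$, which is projective and birational. The canonical bundle of $\fM$ is trivial, so Grauert--Riemenschneider vanishing gives
\begin{equation}\label{eq:vanish}
H^i(\fM,\mathcal O)=0\qquad(i>0).
\end{equation}
Since $\fM$ is flat over $\fp$, the formation of $\cQ$ and $\cQ_\hbar$ commutes with specialization to any $\zeta\in\fp$. This gives the last assertion of the theorem. The fiber $\fM_\zeta$ is irreducible and has the same dimension as its affinization, so it is a symplectic resolution of the fiber of $\MC$.

\subsection{Proof of Theorem \ref{thm:main}(2)}
Consider the summands $\bfN_s$ of $\bfN$ given by the individual flavors and edges. The weights of $\bfN_s$ that are nonzero on $\ft$ form a single $\sW$-orbit; we ignore the summands with no such weights. In the notation of the proof of Lemma \ref{lem:codim1}, the component $\xi=0$ defines a prime divisor $\Delta_s\subset\MC$.

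The $\Delta_s$ span the rational divisor class group of $\MC$. Indeed, the generic fiber over $\fc$ is a torus split by $\ft\times\fp$, so its Picard group is torsion. By Lemma \ref{lem:codim1}, a prime divisor of $\MC$ that does not dominate $\fc$ is principal, or is one of two components over a matter wall. The sum of these two components is principal.

For $\nu\in X_*(T\times F)$ above $\gamma$, regard $y^\nu$ as a rational section of $\widetilde{\cA^\gamma}$. By Lemma \ref{lem:loc}(2), along a matter wall $\chi=0$ this module is generated by any $y^{\nu_0}$ above $\gamma$ with $\langle\chi,\nu_0\rangle=0$. So $y^\nu$ has order $\langle\chi,\nu\rangle$ along $\xi=0$ and order $0$ along $\xi'=0$. At every other divisor $y^\gamma$ is a generator, after multiplication by the power of $c$ occurring in $\Eu_\gamma$.

Let $\gamma_s$ be the weight of $\gamma$ on $\bfN_s$. The modules $\cA^{i\gamma}$ are free over $\CC[\fc]$, so they are determined in codimension one. Hence
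\[
\bigoplus_{i\ge0}\cA^{i\gamma}\cong\bigoplus_{i\ge0}\Gamma\Bigl(\MC,\mathcal O\bigl(i\textstyle\sum_s\gamma_s\Delta_s\bigr)\Bigr).
\]
For a central cocharacter $\nu$ of $G$, the same calculation shows that $\sum_s\nu_s\Delta_s$ is principal.

Every rational vector $(\gamma_s)_s$ comes from a rational cocharacter of $Z(G)\times F$. For the flavors, use the coordinates $m_l$. For the edges, write $t_k$ for the central coordinate at vertex $k$, with $t_0=0$ and $t_n=c$ at fixed vertices. The edge weights are $t_{k+1}-t_k$, together with $2t_0$ and $2t_n-2c$ at fixed edges, and these forms are linearly independent.

So a positive multiple of an ample class on $\fM$ has the form $\sum_s\gamma_s\Delta_s$. As $\Phi$ is an isomorphism in codimension one, its section ring is $\bigoplus_i\cA^{i\gamma}$. Taking $\operatorname{Proj}$ gives $\fM\cong\MC^\gamma$. \qed

\subsection{Proof of Theorem \ref{thm:main}(3)}
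A quantization of $\fM/\fp$ is a flat and complete sheaf of $\CC[\fp][[\hbar]]$-algebras deforming the Poisson algebra $\mathcal O_\fM$. It is \emph{graded} if the scaling action lifts to it with $\deg\hbar=2$. It is \emph{even} if it has a $\CC[\fp]$-linear anti-involution that sends $\hbar$ to $-\hbar$ and is the identity modulo $\hbar$.

We use the following theorem of \cite{BK04} and \cite[\S2.3]{Lo12}. Given \eqref{eq:vanish}, any two even graded quantizations of $\fM/\fp$ are isomorphic as graded quantizations. The quantum Hamiltonian reduction defining $\cQ_\hbar$ is even and graded \cite[\S5.4]{Lo12}.

We construct a second quantization from the Coulomb branch. By part (2), $\fM$ is covered by the affine charts where an element $f\in\cA^{i\gamma}$, $i>0$, does not vanish. Localize $\bigoplus_{\gamma'}\cA^{\gamma'}_\hbar$ at a lift of $f$ modulo each power of $\hbar$. Take the part of $X_*(F)$-degree zero and pass to the inverse limit. The result is a flat deformation of $\bigcup_jf^{-j}\cA^{ij\gamma}$, which is the coordinate ring of the chart. These algebras glue to a graded quantization of $\fM/\fp$, and it is even by Lemma \ref{lem:even}.

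The two quantizations are therefore isomorphic. Taking homogeneous global sections gives a graded homomorphism
\[
\cA_\hbar\longrightarrow\cQ_\hbar .
\]
Modulo $\hbar$ it is the isomorphism of part (1). The source is free over $\CC[\hbar]$ and the target has no $\hbar$-torsion, so the map is injective. The target is nonnegatively graded, so the map is surjective by graded Nakayama. This completes the proof of Theorem \ref{thm:main}. \qed

\end{document}
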